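\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{{\bf 1}}
\newcommand{\g}{{\sf g}}
\newcommand{\Mon}{{\sf Mon}}
\DeclareMathOperator{\Id}{Id}

\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\title{Dimers and the Coulomb gas: local defects of arbitrary charge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the critical dimer model on an arbitrary bipartite isoradial graph with bounded angles, modified near finitely many distant points. We determine the asymptotics of the resulting correlators, including the multiplicative constants.

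For holes of any shape and charge, with total charge zero, we obtain Coulomb's law, as conjectured by Ciucu and by Dub\'edat. The constant is a product over the holes, and the factor of a hole is positive exactly when its complement has a perfect matching. For monomers the factor is the same on every graph; for triangular holes of the hexagonal lattice it has the value predicted by Ciucu and Fischer. For electric correlators we treat all real charges with integer sum, and obtain a finite sum of free field correlators with universal coefficients.

The proof combines an exact inverting kernel for one puncture, a surgery argument, and analytic continuation in the monodromy exponents.
\end{abstract}

\tableofcontents

\section{Introduction}

At large scale, the height function of a critical bipartite dimer model behaves like a free field \cite{Ken01}. The Coulomb gas picture \cite{Nie} makes a finer prediction: any modification of the model near a point should act, from far away, as a combination of electric and magnetic operators for this field. An exponential of the height at a face carries an electric charge. A hole in the graph carries a magnetic charge, the difference between its numbers of black and white vertices.

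Two cases of this prediction were established by Dub\'edat \cite{Dub}, on isoradial graphs of Temperleyan type (superpositions of a graph and its dual). One concerns electric charges in $(-\frac12,\frac12)$ that come in opposite pairs. The other concerns holes consisting of a single vertex, and proves the conjecture of Fisher and Stephenson \cite{FS}. The multiplicative constants are not evaluated there. Their universality, unpaired electric charges and general holes (``islets'') are left as open questions.

The purpose of this article is to answer these questions. We work on all bipartite isoradial graphs with bounded angles, which brings in the hexagonal lattice. The results follow from one asymptotic formula for general local defects (Theorem \ref{Thm:general}). Its specialisations describe electric correlators (Theorem \ref{Thm:electric}) and islets (Theorem \ref{Thm:islets}).

Section 2 discusses earlier work and states the results. Section 3 collects what we need about isoradial graphs. The problem with one puncture is solved in Section 4, and several punctures are glued together in Section 5. Section 6 fixes the normalisation and treats electric correlators. Islets are the subject of Section 7.

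\section{Background and overview}

\subsection{Coulomb gas correlators}

Place electric charges $e_j$ and magnetic charges $q_j$ at points $x_1,\dots,x_n$, with $\sum e_j=\sum q_j=0$, and write $x_{ij}=x_i-x_j$. For the free field associated with dimers, the corresponding correlator has modulus
$$\prod_{i<j}|x_{ij}|^{2e_ie_j+q_iq_j/2}.$$
When all distances are of order $R$, this is of order $R^{-\sum(e_j^2+q_j^2/4)}$. On the lattice the height is deterministic modulo $1$, so electric charges are only defined modulo $\Z$. One therefore expects a sum over neutral choices of representatives, in which several terms may have the same order.

\subsection{Dimers}

\paragraph{Electric correlators.}
Their study goes back to Pinson \cite{Pin}; the result recalled above is in Section 7 of \cite{Dub}. The estimates on the inverse Kasteleyn operator with monodromy were sharpened on the square lattice by Basok and Izyurov \cite{BI}, in connection with double-dimer loops. For points on suitable lines of a periodic lattice, the correlator is a Toeplitz determinant whose symbol has jumps. In that setting the sum over representatives was conjectured by Basor and Tracy \cite{BT} and proved by Deift, Its and Krasovsky \cite{DIK}.

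\paragraph{Holes.}
Hartwig \cite{Har} computed the monomer pair correlation along a diagonal of $\Z^2$. Ciucu \cite{Ci08} conjectured Coulomb's law for arbitrary holes; the version with total charge zero is stated for $\Z^2$ in Section 8.3 of \cite{Dub}. He proved it for several families: symmetric arrangements with one odd hole \cite{Ci05}, triangular holes of even side \cite{Ci09} (see \cite{Ci17} for an extension to periodic graphs), and clusters along a lattice diagonal \cite{Ci14}. Ciucu and Fischer \cite{CF} predicted the exact constants for triangular holes of the hexagonal lattice. To our knowledge, the only earlier result for odd holes in general position is that of \cite{Dub} for monomers, which does not apply to the hexagonal lattice.

\subsection{Main results}

Let $M$ be a bipartite isoradial graph with faces of circumradius $1$ and angles bounded as in \eqref{eq:angles}. The weight of an edge is the length of its dual edge. Let $x_1,\dots,x_n$ ($n\geq2$) be faces with
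\begin{equation}\label{eq:sep}
R\leq|x_i-x_j|\leq LR\qquad(i\neq j).
\end{equation}
We let $R\to\infty$, with $n$, $L$ and the angle bound fixed. Estimates are uniform in all other data, and $\eps>0$ depends only on $n$. We denote by $G$ the Barnes function ($G(1)=1$, $G(z+1)=\Gamma(z)G(z)$) and set
$$\g(s)=G(1+s)G(1-s).$$

\begin{itemize}
\item {\em Electric correlators} (Theorem \ref{Thm:electric}). Let $h$ be the centred height function and $\eta_x=e^{2i\pi h(x)}$, a deterministic phase. For all real $s_j$ with $\sum s_j\in\Z$,
\begin{equation}\label{eq:mainel}
\E\,e^{2i\pi\sum_js_jh(x_j)}=\sum_e\ \prod_j\eta_{x_j}^{s_j-e_j}\g(e_j)\prod_{i<j}|x_{ij}|^{2e_ie_j}+O(R^{-\Delta-\eps}).
\end{equation}
The sum is over $e\in s+\Z^n$ with $\sum e_j=0$ and all $|e_j|<1$, and $\Delta$ is the least value of $\sum e_j^2$ among these.

\item {\em Islets} (Theorem \ref{Thm:islets}). Let $I_j$ be any set of vertices within distance $L$ of $x_j$, with charge $q_j$, and assume $\sum q_j=0$. The ratio of partition functions with and without these vertices removed satisfies
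\begin{equation}\label{eq:mainmon}
\Mon(I_1,\dots,I_n)=\Big(\prod_jc(I_j)+O(R^{-\eps})\Big)\prod_{i<j}|x_{ij}|^{q_iq_j/2}.
\end{equation}
The constant $c(I)$ is given by a finite determinant. It is positive if and only if $M\setminus I$ has a perfect matching.

\item {\em Constants} (Corollaries \ref{Cor:mono} and \ref{Cor:hex}). For a monomer, $c=G(\frac32)^2/\sqrt{2\pi}$ on every graph. For a triangular hole of side $k$ in the hexagonal lattice, in the usual units for lozenge tilings, the constant is $3^{k^2/8}(2\pi)^{-k/2}G(1+\frac k2)^2$.
\end{itemize}

As in \cite{FS,Dub}, the infinite volume limit is taken along planar graphs and the total magnetic charge is zero. The conjectures in \cite{Ci08,CF} are phrased with a limit along tori and also cover non-neutral systems; we do not treat these two variants.

\paragraph{Method.}
Surgery gives the ratio of any two correlators with the same monodromy. It also provides a reference correlator which has no zeros as a function of the complex exponents $s_j$. We evaluate this correlator for small exponents by a variational argument. As its logarithm is holomorphic, the three circles theorem carries the evaluation to all exponents, including those at which the twisted Kasteleyn operator fails to be invertible.

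We take from \cite{Dub} the general framework: Kasteleyn operators with monodromy, Mellin transforms of Kenyon's discrete exponentials \cite{Ken02}, and variation of the exponent. The kernel \eqref{eq:H} is a lattice version of formulae from the theory of twist fields \cite{SMJ,Pal}. The expansion \eqref{eq:minors} resembles expansions of isomonodromic tau functions \cite{GL}. Continuation in the exponents is familiar for Toeplitz determinants \cite{Ehr}, and the use of zero-free regions is in the Lee--Yang tradition (see \cite{Bar}).

\section{Isoradial dimers}

\subsection{Kasteleyn operator and discrete exponentials}

The faces of $M$ tile the plane. Each is a polygon inscribed in a unit circle and contains its circumcentre, with which it is identified. Let $B,W,F$ be the sets of black vertices, white vertices and faces. An edge $(wb)$ is a diagonal of a rhombus $(w,f,b,f')$, listed counterclockwise. We assume that its angle $2\theta_{wb}$ at $w$ satisfies
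\begin{equation}\label{eq:angles}
\theta_0\leq2\theta_{wb}\leq\pi-\theta_0
\end{equation}
for a fixed $\theta_0>0$. Set $K(w,b)=(f'-f)/i$. This is a Kasteleyn matrix for the weights $|f'-f|$ \cite{Ken02}. It acts on functions $u$ on $B$ by $u\mapsto Ku$, and on functions $v$ on $W$ by $v\mapsto vK$.

Orient the sides of the rhombi from $W$ to $F$ and from $F$ to $B$. Define rational functions $E(v,u;z)$ and phases $\eta_v$, for $u,v\in B\cup W\cup F$, by $E(u,u;z)=1$, $\eta=1$ at a root face, and
$$E(v+\alpha,u;z)=\frac{E(v,u;z)}{1+\alpha z},\qquad\eta_{v+\alpha}=\bar\alpha\eta_v$$
for each oriented side $v\to v+\alpha$. If $f=w+\alpha$ and $f'=w+\beta$, then $izK(w,b)E(b,w;z)=(1+\alpha z)^{-1}-(1+\beta z)^{-1}$. This telescopes around a vertex, so that
\begin{equation}\label{eq:KE}
KE(\cdot,u;z)=0,\qquad E(v,\cdot\,;z)K=0.
\end{equation}
On each rhombus we also have
\begin{equation}\label{eq:forms}
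iK(w,b)\eta_b=\eta_f-\eta_{f'},\qquad i\bar\eta_wK(w,b)=\bar\eta_{f'}-\bar\eta_f,\qquad\bar\eta_wK(w,b)\eta_b=\overline{K(w,b)}.
\end{equation}
From now on $u\in W\cup F$, $v\in B\cup F$, and $d\in\{0,1,2\}$ is the number of these two points that are vertices of $M$. By \eqref{eq:angles} they are joined by a path of $O(|v-u|)$ sides. Hence
\begin{equation}\label{eq:Esmall}
E(v,u;z)=e^{-(v-u)z+O(|v-u||z|^2)}\quad(|z|\leq\tfrac12),\qquad E(v,u;z)=z^{-d}\eta_v\bar\eta_u\overline{E(v,u;1/\bar z)}.
\end{equation}

\subsection{Basic estimates}

Let $[v]$ be the closed face if $v\in F$, and the union of the closed edges at $v$ if $v$ is a vertex.

\begin{Lem}\label{Lem:decay}
There are $\delta,c,C>0$ such that, if $y\in[u]$ and $y'\in[v]$ are distinct and $|\arg(z(y'-y))|<\delta$, then
$$|E(v,u;z)|\leq C(1+|z|)^{-d}\exp\Big(-c|v-u|\frac{|z|}{(1+|z|)^2}\Big).$$
\end{Lem}
\begin{proof}
First let $u\neq v$ be faces. We may assume that $y'-y>0$ and, by continuity, that $y,y'$ are interior points and $[y,y']$ contains no vertex. We follow the $O(|v-u|)$ faces met by this segment (the direct path of \cite{DFS}). Suppose it passes from $w+\alpha$ to $w+\beta$ across an edge at $w\in W$. That edge lies on the perpendicular bisector of the two faces, so $\Re(\beta-\alpha)>0$. Therefore $|1+\beta|\geq|1+\alpha|$, and $|1+\beta|\geq|\beta-\alpha|/2\geq c$. For $\delta$ small it follows that $|1+\beta z|\asymp1+|z|$, and
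$$\Big|\frac{1+\alpha z}{1+\beta z}\Big|^2=1-\frac{2\Re((\beta-\alpha)z)}{|1+\beta z|^2}\leq1-\frac{|z|}{(1+|z|)^2}\big(c\,\Re(\beta-\alpha)-C\delta\big).$$
We multiply these bounds, using $\sum\Re(\beta-\alpha)\geq|v-u|-4$, and take $\delta$ small.

If $v\in B$, then $y'$ lies on two adjacent faces $v-\alpha$, $v-\beta$. Their exponentials are $(1+\alpha z)E(v,u;z)$ and $(1+\beta z)E(v,u;z)$, and one of the two factors is at least $c(1+|z|)$ in modulus. The case $u\in W$ is handled in the same way.
\end{proof}

In our notation, Kenyon's inverting kernel \cite{Ken02} reads
\begin{equation}\label{eq:Kinv}
K^{-1}(b,w)=\frac1{2\pi}\int_0^{\overline{(b-w)}\infty}E(b,w;z)\,dz=\frac1{2\pi}\Big(\frac1{b-w}+\frac{\eta_b\bar\eta_w}{\overline{b-w}}\Big)+O(|b-w|^{-2}).
\end{equation}
The expansion follows from \eqref{eq:Esmall} and Lemma \ref{Lem:decay}. On an edge, integration gives $K(w,b)K^{-1}(b,w)=\theta_{wb}/\pi$. Together with \eqref{eq:KE} this gives $KK^{-1}=\Id$ and $K^{-1}K=\Id$, because off the diagonal Lemma \ref{Lem:decay} allows one ray to be used for all neighbours of a vertex.

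\paragraph{Green's formula.}
For a disc $D$, set
$$\langle v,u\rangle_D=\sum_{w\in D}v(w)(Ku)(w)-\sum_{b\in D}(vK)(b)u(b).$$
Only edges with exactly one endpoint in $D$ contribute. Taking $v=K^{-1}(b,\cdot)$ gives a discrete Cauchy formula. In particular, $K^{-1}$ is the only inverse which is $O(|b-w|^{-1})$.

\begin{Lem}\label{Lem:fd}
\begin{enumerate}
\item If $g$ is holomorphic and bounded by $1$ in $B(b,r)$, $r\geq3$, then $(gK)(b)$ and $((\bar\eta\bar g)K)(b)$ are $O(r^{-2})$.
\item Let $D$ have radius of order $R$, and let $f,g$ be holomorphic and $O(1)$ within distance $cR$ of $\partial D$. They may be multivalued, provided the product being summed is single-valued. Then
$$\langle g,f\rangle_D=\overline{\langle\bar\eta\bar g,\eta\bar f\rangle_D}=\frac1i\oint_{\partial D}gf\,dz+O(1),\qquad\langle g,\eta\bar f\rangle_D=O(1),\qquad\langle\bar\eta\bar g,f\rangle_D=O(1).$$
\end{enumerate}
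\end{Lem}
\begin{proof}
Expanding \eqref{eq:KE} at $z=0$ shows that $gK=0$ for $g(w)=1$ and $g(w)=w$. With Taylor's formula and \eqref{eq:forms}, this gives 1. For 2., the dual edges of the contributing edges form a cycle of length $O(R)$ within $O(1)$ of $\partial D$. The first expression is a Riemann sum along this cycle. For the last two, we sum by parts using \eqref{eq:forms} and $|\eta|=1$.
\end{proof}

\subsection{Infinite volume limit and height function}

Consider finite graphs $\Xi$, each a subgraph of $M$ with possibly some pendant copies of edges added, and each containing all vertices of $M$ enclosed by its cycles. By Kasteleyn's theorem \cite{Kas}, the partition function is $\mc Z(\Xi)=|\det K_\Xi|$. An {\em exhaustion} is a sequence of such graphs which agree with $M$ on balls of radius tending to infinity, and for which $K_\Xi^{-1}\to K^{-1}$ pointwise. In \cite{Dub} exhaustions are provided by Temperleyan domains. For general $M$ we borrow the volume sampling argument from least squares regression \cite{DW}.

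\begin{Lem}
Exhaustions exist.
\end{Lem}
\begin{proof}
Take the graph induced on $D=B(0,N)$, and add a pendant black vertex for each edge from $W\cap D$ to $B\setminus D$. Let $\partial$ consist of the pendant vertices and the black vertices of $D$ with a neighbour outside $D$. No cycle encloses a vertex of $\partial$, and $|\partial|=O(N)$. On this graph $K$ is onto, by \eqref{eq:Kinv}. By the Cauchy formula, an element $u$ of its kernel is determined by $u_{|\partial}$, and
\begin{equation}\label{eq:l2}
|u(b)|\leq CN^{-1/2}\|u\|_{\ell^2(\partial)}\qquad(|b|\leq N/2).
\end{equation}
Let the $k$ columns of $U$ be an orthonormal basis of the boundary values of the kernel. If $Z\subset\partial$ has $k$ elements and the minor $\det U_Z$ is non-zero, deleting $Z$ gives a graph $\Xi$ with $K_\Xi$ invertible.

Let $|w|\leq N^{1/4}$ and $y=K^{-1}(\cdot,w)_{|\partial}$, so that $\|y\|^2=O(1/N)$. The boundary values of $K_\Xi^{-1}(\cdot,w)$ are $y^Z=y-UU_Z^{-1}y_{|Z}$, and $y^Z(b)\det U_Z=\pm\det(U\ y)_{Z\cup\{b\}}$ for $b\notin Z$. By the Cauchy--Binet formula,
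$$\sum_Z|\det U_Z|^2=1,\qquad\sum_Z|\det U_Z|^2\|y^Z\|^2\leq(k+1)\|y\|^2=O(1).$$
Summing over $w$, we find one $Z$ for which $\|y^Z\|=O(N^{1/4})$ for all these $w$. It remains to apply \eqref{eq:l2} to $K_\Xi^{-1}(\cdot,w)-K^{-1}(\cdot,w)$.
\end{proof}

If $K'$ differs from $K$ in finitely many entries, then $K'K^{-1}-\Id$ has finitely many non-zero rows. Along any exhaustion,
\begin{equation}\label{eq:limit}
\det(K'K^{-1})=\lim\det K'_\Xi/\det K_\Xi.
\end{equation}
In particular the dimer measures converge to the law of a random matching $\mathfrak m$ of $M$. If $K'$ is obtained by multiplying finitely many edge entries by complex numbers $t_e$, then $\det(K'K^{-1})=\E\prod_{e\in\mathfrak m}t_e$.

The height function vanishes at the root face and satisfies $h(f')-h(f)=\ind_{(wb)\in\mathfrak m}-\theta_{wb}/\pi$ on each rhombus. It is centred, and $e^{2i\pi h(f)}=\eta_f$.

\section{Monodromy around a face}

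In this section there is one puncture, at a face $x$ taken as the origin. Vertices are lifted to the universal cover of $\C\setminus\{0\}$. Functions on $B$ have monodromy $e^{2i\pi s}$ and functions on $W$ have monodromy $e^{-2i\pi s}$. We set $\sigma=\Re s$. Estimates are locally uniform in the strip $|\sigma|<1$, for lifts with bounded argument.

\subsection{Discrete powers}

Set $E_b(z)=E(b,x;z)$ and $E_w(z)=E(x,w;-z)$. For a vertex $v$, Lemma \ref{Lem:decay} bounds $E_v$ near every ray $\arg z=-\arg y$ with $y\in[v]$. Integrating along $\arg z=-\arg v$, define
$$\hat E_v(\lambda)=-\frac{\sin\pi\lambda}\pi\int_0^\infty z^{-\lambda-1}E_v(z)\,dz,\qquad f^+_\lambda(v)=\frac1{\Gamma(-\lambda)}\int_{|z|\leq1}z^{-\lambda-1}E_v(z)\,dz.$$
Both extend from $-1<\Re\lambda<0$ to entire functions of $\lambda$. The transform of $(1+\alpha z)^{-1}$ is $\alpha^\lambda$, so $\hat E_v(\lambda)=v^\lambda$ when $v$ lies on the face $x$. The neighbours of a vertex can be given a common ray, so by \eqref{eq:KE} the functions $\hat E_\cdot(\lambda)$ on $B$ and on $W$ are annihilated by $K$.

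By \eqref{eq:Esmall} and Lemma \ref{Lem:decay},
\begin{equation}\label{eq:powers}
f^+_\lambda(v)=v^\lambda(1+O(1/|v|)),
\end{equation}
locally uniformly in $\lambda$. (For $\Re\lambda>-1$, use a Hankel contour whose loop has radius $c/|v|$.) Put $f^-_\lambda(b)=\eta_b\overline{f^+_{\bar\lambda}(b)}$ and $f^-_\lambda(w)=\bar\eta_w\overline{f^+_{\bar\lambda}(w)}$. The inversion in \eqref{eq:Esmall} gives
\begin{equation}\label{eq:outer}
\int_{|z|\geq1}z^{-\lambda-1}E_v(z)\,dz=\Gamma(1+\lambda)f^-_{-\lambda-1}(v)\times\begin{cases}\bar\eta_x&v\in B,\\-\eta_x&v\in W.\end{cases}
\end{equation}
A {\em mode} is a pair $(\omega,k)$ with $\omega=\pm$ and $k\geq0$ an integer. Define
\begin{equation}\label{eq:p}
\begin{aligned}
p_{+,k}(b)&=\Gamma(1+k+s)\hat E_b(k+s),&p_{-,k}(b)&=\eta_x\Gamma(1+k-s)\hat E_b(s-k-1),\\
2\pi p^*_{+,k}(w)&=\Gamma(1+k-s)\hat E_w(k-s),\quad&2\pi p^*_{-,k}(w)&=-\bar\eta_x\Gamma(1+k+s)\hat E_w(-s-k-1).
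\end{aligned}
\end{equation}
Then $Kp=0$ and $p^*K=0$. With $t(\lambda)=\Gamma(1+\lambda)/\Gamma(-\lambda)$, \eqref{eq:outer} yields
\begin{equation}\label{eq:split}
\begin{aligned}
p_{\omega,k}&=f^\omega_{k+\omega s}+\eta_x^{-\omega}t(k+\omega s)f^{-\omega}_{-k-1-\omega s},\\
2\pi p^*_{\omega,k}&=f^\omega_{k-\omega s}-\eta_x^{\omega}t(k-\omega s)f^{-\omega}_{-k-1+\omega s}.
\end{aligned}
\end{equation}
Thus the puncture couples holomorphic and antiholomorphic powers. We record the coupling in a matrix $T$, whose only non-zero entries are
$$T_{(\omega,k),(-\omega,k)}=\eta_x^\omega\,t(k-\omega s).$$

\subsection{Inverting kernel}

For $|\arg b-\arg w|\leq\pi$, set
\begin{equation}\label{eq:H}
H(b,w)=K^{-1}(b,w)+\frac{\sin\pi s}{2\pi^2}\iint\Big(\frac\zeta z\Big)^s\frac{E_b(z)E_w(\zeta)}{z+\zeta}\,dz\,d\zeta.
\end{equation}
The rays are $\arg z=-\arg b$ and $\arg\zeta=-\arg w$. If they are nearly opposite, one is tilted by $\delta/2$ towards the other, so that $|z+\zeta|\asymp|z|+|\zeta|$.

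\begin{Lem}\label{Lem:H}
\begin{enumerate}
\item $H$ extends to a kernel with monodromy $e^{2i\pi s}$ in $b$ and $e^{-2i\pi s}$ in $w$. It satisfies $KH=\Id$, $HK=\Id$ and $H=O(1)$. If $|s|\leq\rho\leq\frac14$, the second term of \eqref{eq:H} is $O(\max(|b|,|w|)^{2\rho-1})$.
\item For fixed $\nu>0$,
\begin{align*}
H(b,w)&=-\frac1{2\pi}\sum_{k+\omega\sigma<\nu}p_{\omega,k}(b)f^\omega_{-k-1-\omega s}(w)+O(|w|^{-\nu-1})&&(b=O(1)),\\
H(b,w)&=\sum_{k-\omega\sigma<\nu}f^\omega_{-k-1+\omega s}(b)p^*_{\omega,k}(w)+O(|b|^{-\nu-1})&&(w=O(1)).
\end{align*}
\item If a finitely supported linear form $\ell$ vanishes on all $p_{+,k}$, then $\ell H$ is finitely supported. Likewise, if $\xi$ is finitely supported and $\sum_wp^*_{+,k}(w)\xi(w)=0$ for all $k$, then $H\xi$ is finitely supported.
\end{enumerate}
\end{Lem}
\begin{proof}
1. By Lemma \ref{Lem:decay}, the double integral is bounded by a multiple of
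$$\int_0^\infty\!\!\int_0^\infty\frac{(a'/a)^\sigma\,da\,da'}{(a+a')(1+a)(1+a')}<\infty.$$
If $|s|\leq\rho$, integrating in $a$ leaves $O(\max(a',1/a')^{2\rho}(1+a')^{-2})$. Restoring the exponential factor of $E_w$ then gives $O(|w|^{2\rho-1})$. The roles of $b$ and $w$ can be exchanged.

Next, replace $\arg b$ by $\arg y$ in \eqref{eq:H} and in the condition preceding it, where $y$ moves in the lift of $[b]$. The result is locally constant in $y$. To see that its extension by monodromy is continuous, we compare its values $H_\pm$ at $\arg y-\arg w=\pm\pi$. In that situation $x$ lies on the segment $[w,y]$. The pole $\zeta=-z$ contributes the integral of $E_b(z)E_w(-z)=E(b,w;z)$ in the direction $\overline{y-w}$, which is $2\pi K^{-1}(b,w)$ by Lemma \ref{Lem:decay}. By the Plemelj formula, the two double integrals equal $e^{\pm i\pi s}(J\pm2\pi^2iK^{-1}(b,w))$, with the same principal value $J$. Hence
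$$H_\pm=e^{\pm i\pi s}\Big(\cos(\pi s)K^{-1}(b,w)+\frac{\sin\pi s}{2\pi^2}J\Big),$$
and $H_+=e^{2i\pi s}H_-$, as needed. So any $y\in[b]$ may be used to compute $H(b,w)$. Choosing $y=w'$ for all neighbours $b$ of $w'$, we get $KH=\Id$ from \eqref{eq:KE}. Moving the other ray gives $HK=\Id$.

2. Let $b=O(1)$ and let $w$ be large. In \eqref{eq:Kinv} we may integrate over $z=-\zeta$, with $\arg\zeta=-\arg w$. This gives
\begin{equation}\label{eq:phi}
H(b,w)=-\frac1{2\pi}\int\zeta^s\phi_b(\zeta)E_w(\zeta)\,d\zeta,\qquad\phi_b(\zeta)=\zeta^{-s}E_b(-\zeta)-\frac{\sin\pi s}\pi\int\frac{z^{-s}E_b(z)}{z+\zeta}\,dz.
\end{equation}
The linear map $E_b\mapsto\phi_b$ sends $(1+\alpha z)^{-1}$ to $\alpha^s/(1-\alpha\zeta)$. The function $E_b$ has bounded degree and vanishes at infinity, and its poles lie on an arc of the unit circle at angular distance $\delta$ from its ray. Cauchy's formula around this arc writes $E_b$ as a bounded superposition of functions $(1+\alpha z)^{-1}$. Consequently $\phi_b$ is rational, and
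$$\phi_b(\zeta)=\sum_{k\geq0}\hat E_b(s+k)\zeta^k\quad(|\zeta|\leq\tfrac12),\qquad\phi_b(\zeta)=-\sum_{k\geq0}\hat E_b(s-k-1)\zeta^{-k-1}\quad(|\zeta|\geq2),$$
with uniform bounds. For $\frac12\leq|\zeta|\leq2$, the integrand in \eqref{eq:phi} is exponentially small, by Lemma \ref{Lem:decay} applied to $E(b,w;-\zeta)$ and to $E_w$. We insert the truncated series and use \eqref{eq:outer} and \eqref{eq:p}; Lemma \ref{Lem:decay} bounds the remainders. This is the first expansion. Exchanging $(b,z,s)$ with $(w,\zeta,-s)$ gives the second.

3. The Taylor series of the rational function $\ell\phi$ vanishes, so $\ell H(w)=0$ for large $w$ by \eqref{eq:phi}. The other statement is symmetric.
\end{proof}

\paragraph{Sum along a branch cut.}
Let $\gamma$ be an oriented segment containing no vertex. For a kernel $N$, set
$$\Sigma(\gamma;N)=-2\pi\sum(f'-f)N(b,w).$$
The sum is over the edges $(wb)$ crossed by $\gamma$, which passes there from the face $f$ to the face $f'$. The lifts of $b$ and $w$ are taken adjacent. The next lemma is the source of the universal constants.

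\begin{Lem}\label{Lem:barnes}
If $\gamma$ starts at $x$ and has length $r\geq1$, and $|s|\leq\frac14$, then
$$\Sigma(\gamma;H-K^{-1})=-2s\log r+\frac{\g'(s)}{\g(s)}+O(1/r).$$
\end{Lem}
\begin{proof}
Rotate so that $\gamma=[0,r]$. For every edge crossed, both rays in \eqref{eq:H} can be moved to $(0,\infty)$. Let $\Theta(f)=E(f,x;z)E(x,f;-\zeta)$. A computation on one rhombus gives
$$\Theta(f)-\Theta(f')=(z+\zeta)(f'-f)E_b(z)E_w(\zeta).$$
The sum therefore telescopes. If $f=r+O(1)$ is the last face,
$$\Sigma(\gamma;H-K^{-1})=-\frac{\sin\pi s}\pi\int_0^\infty\!\!\int_0^\infty\Big(\frac\zeta z\Big)^s\frac{1-\Theta(f)}{(z+\zeta)^2}\,dz\,d\zeta.$$
We may replace $\Theta(f)$ with $e^{-r(z+\zeta)}+e^{-r(1/z+1/\zeta)}$ at a cost $O(1/r)$. Indeed, for $z,\zeta\leq1$ and $a=z+\zeta$, \eqref{eq:Esmall} and Lemma \ref{Lem:decay} give $\Theta(f)-e^{-ra}=O((a+ra^2)e^{-cra})$. The region $z,\zeta\geq1$ is its image under inversion. The two remaining regions contribute $O(r^{2|\sigma|-2})$.

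Now set $z=at$, $\zeta=a(1-t)$, and let $\psi=\Gamma'/\Gamma$. We have $\int_0^\infty(1-e^{-ra}-e^{-r'/a})\frac{da}a=\log(rr')-2\psi(1)$. The double integral becomes
$$\int_0^1\Big(\frac{1-t}t\Big)^s\Big(\log\frac{r^2}{t(1-t)}-2\psi(1)\Big)dt=\frac{\pi s}{\sin\pi s}\big(2\log r+2-\psi(1+s)-\psi(1-s)\big).$$
Finally, $\g'(s)/\g(s)=s\big(\psi(1+s)+\psi(1-s)-2\big)$.
\end{proof}

\section{Surgery}

\paragraph{Set-up.}
We return to $n$ punctures satisfying \eqref{eq:sep}. Let $D_j=B(x_j,R/4)$ and $r(z)=\min_j|z-x_j|$. Let
$$\mc V=\Big\{s\in\R^n:\ \sum s_j=0,\ \max s_j-\min s_j\leq1\Big\}.$$
These are the vectors of least Euclidean norm in their class modulo $\{m\in\Z^n:\sum m_j=0\}$. They satisfy $|s_j|\leq1-\frac1n$. The exponent $s$ ranges over a small neighbourhood $\mc U$ of $\mc V$ in $\{s\in\C^n:\sum s_j=0\}$, depending only on $n$, and $\sigma=\Re s$.

A {\em section} is a multivalued function $u=u_0\exp(i\sum s_j\arg(z-x_j))$ with $u_0$ single-valued. By $|u|$ we mean $|u_0|$. Near $x_j$ we identify $u$ with
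$$u_0\exp\Big(is_j\arg(z-x_j)+i\sum_{l\neq j}s_l\arg\frac{z-x_l}{x_j-x_l}\Big),$$
with principal arguments in the sum. Section 4 applies to this function, and we add an index $j$ to the objects defined there. On white vertices, $s$ is replaced by $-s$.

Choose a point $o$ at distance of order $R$ from the punctures, such that each segment $\gamma_j=[x_j,o]$ contains no vertex and stays at distance $cR$ from the other punctures. With these branch cuts, $K$ acting on sections is represented by a matrix $K_s$. The entry of an edge crossed by $\gamma_j$ is multiplied by $e^{-2i\pi s_j}$ if its white endpoint is on the left, and by $e^{2i\pi s_j}$ otherwise. Hence
$$\tau_0(s):=\E\,e^{2i\pi\sum s_jh(x_j)}$$
equals $\det(K_sK^{-1})$ times the exponential of a linear function of $s$. When $\tau_0\neq0$, $S=K^{-1}(K_sK^{-1})^{-1}$ inverts $K$ on sections, and $S(b,w)=O(1/|b|)$ as $b\to\infty$.

\paragraph{Defects.}
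A {\em defect} at $x_j$ consists in dropping the equation $Ku=0$ at some white vertices, and imposing other linear conditions. Formally, it is a pair $\mc O_j=(V_j,\ell_j)$. Here $V_j$ is a list of white vertices in $B(x_j,L)$, and $\ell_j$ is a list of at most $L$ linear forms in the values of $u$ on $B(x_j,L)$, with coefficients bounded by $L$. Lifts with bounded argument are fixed for these vertices. The {\em charge} is $q_j=|\ell_j|-|V_j|$, and we assume $\sum q_j=0$.

Let $V$ and $\ell$ be the concatenated lists. The correlator of $\mc O=(\mc O_j)_j$ is
$$\tau(\mc O)=\tau_0\det\big(\ell\,S(\cdot,w)\big)_{w\in V}.$$
Let $K_{\mc O}$ be $K_s$ with the rows in $V$ replaced by $\ell$. Up to an exponential factor, $\tau(\mc O)$ equals $\det(K_{\mc O}K^{-1})$, and this defines it when $\tau_0=0$. For real $s$ the factor has modulus $1$.

Let $\Delta=\Delta(\sigma,q)$ be the minimum of $\sum(e_j^2+q_j^2/4)$ over $e\in\sigma+\frac q2+\Z^n$ with $\sum e_j=0$. Set
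$$\mc E=\Big\{e\in s+\tfrac q2+\Z^n:\ \sum e_j=0,\ |\Re e_j|<1\Big\},\qquad m_j^\pm=\frac{q_j}2\pm(e_j-s_j)\in\Z.$$
To $e_j$ we attach the sets of modes
\begin{equation}\label{eq:ground}
\mc I_j=\{(\omega,k):0\leq k<m_j^\omega\},\qquad\mc J_j=\{(\omega,k):0\leq k<-m_j^\omega\}
\end{equation}
and the local coefficient
\begin{equation}\label{eq:d}
d_j(e_j)=\det\begin{pmatrix}\ell_jH_j&\ell_jp_{\mc I_j}\\p^*_{\mc J_j}&T_{\mc J_j\mc I_j}\end{pmatrix},
\end{equation}
where the first block of columns is indexed by $V_j$. Finally, let
\begin{equation}\label{eq:C}
\mc C(\mc O)=\sum_{e\in\mc E}\pm\prod_jd_j(e_j)\prod_{i<j}|x_{ij}|^{2(e_ie_j-s_is_j)+q_iq_j/2}\Big(\frac{x_{ij}}{|x_{ij}|}\Big)^{m_i^+m_j^+-m_i^-m_j^-}.
\end{equation}
The signs are those produced by \eqref{eq:minors} and \eqref{eq:cauchy} below. They depend only on the integers $m_j^\pm$ and $|V_j|$. Our aim in this section is to show that $\tau(\mc O)$ is asymptotically proportional to $\mc C(\mc O)$.

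\paragraph{Continuous kernels.}
If $\Phi$ depends on $s$, let $\Phi^\dagger$ be the complex conjugate of its value at $-\bar s$. Set
$$\Pi(z)=\prod_j(z-x_j)^{s_j},\qquad\Psi(z,w)=\frac{\Pi(z)}{\Pi(w)(z-w)}=\sum_{k\geq0}\Phi_{j,+,k}(z)(w-x_j)^{k-s_j},$$
where the expansion is for $w$ near $x_j$. For $z$ near $x_i$ we have
\begin{equation}\label{eq:A}
\Phi_{j,+,k}(z)=\delta_{ij}(z-x_j)^{s_j-k-1}+\sum_{l\geq0}A_{(i,+,l),(j,+,k)}(z-x_i)^{s_i+l},
\end{equation}
which defines a block $A^+$. Put $\Phi_{j,-,k}=\eta\,\Phi^\dagger_{j,+,k}$, $A^-=(A^+)^\dagger$ and $A=A^+\oplus A^-$.

For $r(b)\geq R^{1/2}$, an approximate inverse of $K$ is given by
\begin{equation}\label{eq:vb}
v_b(w)=\frac1{2\pi}\big(\Psi(b,w)+\eta_b\bar\eta_w\Psi^\dagger(b,w)\big)+\ind_{|w-b|\leq r(b)/2}\,\mc R(b,w),
\end{equation}
where $\mc R$ is the remainder in \eqref{eq:Kinv}. Inside the disc $|w-b|\leq r(b)/2$, the difference $v_b-K^{-1}(b,\cdot)$ has the form $g+\bar\eta\bar g'$, with $g,g'$ holomorphic and $O(1/r(b))$ on a larger disc. By Lemma \ref{Lem:fd},
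\begin{equation}\label{eq:near}
(v_bK-\delta_b)(b')=\begin{cases}O(r(b)^{-3})&|b'-b|<r(b)/2-2,\\O(r(b)^{-2})&\big||b'-b|-r(b)/2\big|\leq2.\end{cases}
\end{equation}

\paragraph{Mode coefficients.}
Fix $\nu$, large in terms of $n$ and the $q_j$. Set $\Lambda(z)=\max(1,R/r(z))^\nu$ and $\|u\|=\sup|u|/\Lambda$. Let $\mc H$ be the space of sections $u$ on $B$ which are $O(1/|b|)$ at infinity and for which $\xi=Ku$ is supported on $V$. The regular and polar coefficients of $u\in\mc H$ are
\begin{align*}
X_{j,\omega,k}&=\tfrac1{2\pi}\langle f^\omega_{-k-1-\omega s_j},u\rangle_{D_j},&\hat X_{j,\omega,k}&=R^{k+\omega\sigma_j}X_{j,\omega,k}&&(k+\omega\sigma_j<\nu),\\
Y_{j,\omega,k}&=\tfrac1{2\pi}\langle f^\omega_{k-\omega s_j},u\rangle_{D_j},&\hat Y_{j,\omega,k}&=R^{-k-1+\omega\sigma_j}Y_{j,\omega,k}&&(k-\omega\sigma_j<\nu).
\end{align*}
By \eqref{eq:powers}, $\hat X$ and $\hat Y$ are $O(\|u\|)$. Also $|X|\leq R|\hat X|$ and $|\hat Y|\leq|Y|$. We restrict $A$ to these modes, as a map from $Y$ to $X$. In the rescaled coordinates its matrix $\hat A$ is bounded, by scaling. Write $H,P,P^*,T$ for the block diagonal matrices formed from the $H_j,p,p^*,T$ of the various punctures.

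\begin{Lem}\label{Lem:modes}
For $R$ large and $u\in\mc H$:
\begin{enumerate}
\item $Y=TX+P^*\xi$;
\item $u=H\xi+PX+O(R^{-\nu}\|u\|)$ on each $B(x_j,L)$;
\item $\|u\|\leq C(|\hat Y|+R^{-\nu/2}|\xi|)$;
\item $\hat X=\hat A\hat Y+O(R^{-1}\log R\,\|u\|)$.
\end{enumerate}
\end{Lem}
\begin{proof}
{\bf Step 1.} Since $p^*K=0$, we have $\langle p^*,u\rangle_{D_j}=\sum_{D_j}p^*\xi$. By \eqref{eq:split}, this is 1. For $b\in D_j$, the Cauchy formula reads
\begin{equation}\label{eq:cauchyH}
u(b)=(H_j\xi)(b)-\langle H_j(b,\cdot),u\rangle_{D_j}.
\end{equation}
With Lemma \ref{Lem:H}, this gives 2. It also gives $|u(b)|\leq C(|\xi|+R\|u\|)$, whence
\begin{equation}\label{eq:inner}
|u(b)|/\Lambda(b)\leq CR^{-\nu/2}(|\xi|+R\|u\|)\qquad\text{if }r(b)\leq R^{1/2}.
\end{equation}

{\bf Step 2.} Let $\Psi_j(z,w)$ be the sum of the terms with $k-\sigma_j<\nu$ in the expansion of $\Psi$ at $w=x_j$. Set $\tilde\Psi=\Psi-\sum_j\ind_{D_j}(w)\Psi_j$. We claim that, for $|z-w|\geq r(z)/4$,
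\begin{equation}\label{eq:claim}
|\tilde\Psi(z,w)|\,\Lambda(w)\leq C\,\frac{\Lambda(z)}{r(z)}\min\Big(1,\frac{R+r(z)}{r(w)}\Big).
\end{equation}
If $w$ lies in no $D_j$, this follows from $|\Pi(z)|\leq C\Lambda(z)$ and $r(w)\leq5|z-w|$. So let $w\in D_j$, and put $a=\min(|z-x_j|,R)$.

If $r(w)\leq|z-x_j|/2$, Cauchy's estimate for the Taylor remainder in $B(x_j,\frac34a)$ gives
$$|\tilde\Psi(z,w)|\leq C\,\frac{|\Pi(z)|(R/a)^{\sigma_j}}{|z-x_j|}\Big(\frac{r(w)}a\Big)^\nu.$$
This suffices, because $|\Pi(z)|(R/a)^{\sigma_j+\nu}\leq C\Lambda(z)$. If $r(w)>|z-x_j|/2$, then $r(z)=|z-x_j|$. In that case $\Psi$ and each subtracted term are bounded by $Cr(z)^{-1}(r(w)/r(z))^\lambda$ for some $\lambda<\nu$. The claim follows. The same bounds hold for $\Psi$ and for $\Psi-\Psi_j$ within distance $cR$ of $\partial D_j$.

{\bf Step 3.} Let $r(b)\geq R^{1/2}$, and set $v_{b,j}=\frac1{2\pi}(\Psi_j+\eta_b\bar\eta\Psi_j^\dagger)(b,\cdot)$. Both $v_b$ and $u$ decay like the inverse distance, so Green's formula has no term at infinity: $\sum(v_bK)u=\sum v_b\xi$. By the definition of $\langle\cdot,\cdot\rangle_{D_j}$,
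$$\sum_B\Big(v_bK-\sum_j\ind_{D_j}\,(v_{b,j}K)\Big)u=\sum_j\langle v_{b,j},u\rangle_{D_j}+\sum_V\Big(v_b-\sum_j\ind_{D_j}v_{b,j}\Big)\xi.$$
On the left, use \eqref{eq:near} near $b$; there $v_{b,j}K=O(r(b)^{-3})$ on $D_j$. At any other vertex $b'$, Lemma \ref{Lem:fd} on a disc of radius $cr(b')$ bounds the summand by $C\|u\|r(b')^{-2}$ times the right-hand side of \eqref{eq:claim}. (For $r(b')=O(1)$, \eqref{eq:claim} alone gives this.) Hence the left-hand side is $u(b)+O(\mathrm{err})$, where
$$\mathrm{err}=\|u\|\,\Lambda(b)\,\frac{\log(R+r(b))}{r(b)}.$$
The sum over $V$ is also $O(\mathrm{err})$, by \eqref{eq:claim} and $|\xi(w)|\leq C\Lambda(w)\|u\|$. From \eqref{eq:A} and scaling,
\begin{equation}\label{eq:Phi}
R^{k+1-\omega\sigma_j}|\Phi_{j,\omega,k}(b)|\leq C\max(1,R/r(b))^{\max(1,\,k+1-\omega\sigma_j)},
\end{equation}
with an extra factor $R/r(b)$ when $r(b)\geq R$. In particular the left-hand side is always $O(\Lambda(b)R/r(b))$. So by \eqref{eq:powers}, replacing the powers in $v_{b,j}$ with the functions $f^\omega_{k-\omega s_j}$ costs $O(\mathrm{err})$. We obtain
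\begin{equation}\label{eq:rep}
u(b)=\sum Y_{j,\omega,k}\Phi_{j,\omega,k}(b)+O(\mathrm{err}).
\end{equation}

{\bf Step 4.} By \eqref{eq:Phi}, the terms of \eqref{eq:rep} with $k+1-\omega\sigma_j\leq\nu$ are $O(\Lambda(b)|\hat Y|)$. The others are $O(\Lambda(b)R^{1-\nu}|Y|)$, and $|Y|\leq C(R\|u\|+|\xi|)$ by 1. Combining this with \eqref{eq:inner},
$$\|u\|\leq C(|\hat Y|+R^{-\nu/2}|\xi|)+o(1)\|u\|,$$
which proves 3. For 4., insert \eqref{eq:rep} in the definition of $X$, and apply \eqref{eq:powers}, Lemma \ref{Lem:fd} and \eqref{eq:A}.
\end{proof}

\paragraph{Reduction to a finite determinant.}

\begin{Lem}\label{Lem:matrix}
For $R$ large and $s\in\mc U$, there is a square matrix $\mathbf M(\mc O)$ which maps $(\xi,X)$ to $(\ell u,0)$ for every $u\in\mc H$, and satisfies
$$\det\mathbf M(\mc O)=\mc C(\mc O)+O(R^{|\sigma|^2-\Delta-1/n}).$$
For two given families of defects, the lower right blocks $\mathbf M_{22}$ can be taken equal.
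\end{Lem}
\begin{proof}
{\bf Step 1.} If two linear maps satisfy $|F_1u|\leq a|F_2u|$ for all $u$, then $F_1=QF_2$ for some $Q$ of norm at most $a$. So by 3. and 4. of Lemma \ref{Lem:modes},
$$X=A'Y+Q\xi,\qquad\hat A'=\hat A+O(R^{-1}\log R),\quad Q=O(R^{1-\nu/2}).$$
Using 1., 2. and 3. in the same way, we find a matrix with the required action, of the form
$$\mathbf M=\begin{pmatrix}\ell H&\ell P\\-A'P^*&\Id-A'T\end{pmatrix}+O(R^{1-\nu/2}).$$
For two families of defects, we construct the second block row once, for the union of their sets $V$. Only $2n$ rows of $A'$ can be unbounded, and these are $O(R)$. The error term therefore changes the determinant by $O(R^{2n+1-\nu/2})$, which is negligible for $\nu$ large.

We expand the main term along the block $\Id$ and apply the Cauchy--Binet formula. Its determinant is
\begin{equation}\label{eq:minors}
\sum_{|\mc I|=|\mc J|}(-1)^{|\mc I|}\det A'_{\mc I\mc J}\ \det\begin{pmatrix}\ell H&\ell P_{\mc I}\\P^*_{\mc J}&T_{\mc J\mc I}\end{pmatrix},
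\end{equation}
where $\mc I,\mc J$ are sets of triples $(j,\omega,k)$.

{\bf Step 2.} For a given term, let $m_j^\omega$ be the number of triples $(j,\omega,\cdot)$ in $\mc I$ minus their number in $\mc J$. After reordering, the last matrix in \eqref{eq:minors} is block diagonal, with bounded entries. Its determinant vanishes unless $m_j^++m_j^-=q_j$ for all $j$. Assume this, and set $e_j=s_j+(m_j^+-m_j^-)/2$. We have $\det A'_{\mc I\mc J}=R^{-\pi_0}\det\hat A'_{\mc I\mc J}$, where
$$\pi_0=\sum_{\mc I}(k+\tfrac12+\omega\sigma_j)+\sum_{\mc J}(k+\tfrac12-\omega\sigma_j)=\sum_j\Big((\Re e_j)^2+\frac{q_j^2}4\Big)-|\sigma|^2+N.$$
Here $N$ is a non-negative integer, which vanishes exactly when $\mc I,\mc J$ are given by \eqref{eq:ground}. Three kinds of terms fall within the stated error.
\begin{itemize}
\item {\em Terms with $\mu=\sum e_j=\sum m_j^+\neq0$.} Every monomial of $\det\hat A'_{\mc I\mc J}$ contains at least $|\mu|$ entries coupling $+$ with $-$. So this minor is $O((R^{-1}\log R)^{|\mu|})$. If $\mu>0$, the largest $\Re e_j$ is at least $\frac1n$, and lowering it by $1$ increases $\sum(\Re e_j)^2$ by at most $1-\frac2n$. Repeating this $\mu$ times shows that $\pi_0+|\mu|\geq\Delta-|\sigma|^2+\frac2n$. The case $\mu<0$ is symmetric.
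\item {\em Terms with $\mu=0$ and $N\geq1$.} Here $\pi_0\geq\Delta-|\sigma|^2+1$.
\item {\em Terms with $\mu=0$ and some $|\Re e_j|\geq1$.} The extreme values of $\Re e_j$ then differ by more than $1+\frac1n$. Moving each by $1$ towards the other shows that $\pi_0\geq\Delta-|\sigma|^2+\frac2n$.
\end{itemize}

{\bf Step 3.} The remaining terms are indexed by $e\in\mc E$, and in them we may replace $A'$ with $A$. For a given sign $\omega$, no puncture occurs in both the rows and the columns. Thus the minor of $A^+$ is a confluent Cauchy determinant. The regular factors of $\Pi$ act triangularly on Taylor coefficients, so that
\begin{equation}\label{eq:cauchy}
\det A^+_{\mc I\mc J}=\pm\prod_j\Big(\prod_{i\neq j}|x_{ij}|^{s_i}\Big)^{m_j^+}\prod_{i<j}x_{ij}^{m_i^+m_j^+}.
\end{equation}
The minor of $A^-$ is obtained by applying $\dagger$ and replacing $m^+$ with $m^-$. Multiplying the two gives \eqref{eq:C}.
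\end{proof}

\paragraph{A reference correlator.}
For $s$ on the boundary of $\mc V$, several terms of \eqref{eq:C} have the same order and may cancel. We now choose defects for which only one term is present. Let $(w_jb_j)$ be an edge of the face $x_j$. Let $\mc O_j^*$ have $V_j=\{w_j\}$ and the single form
$$u\mapsto\kappa_j'(Ku)(w_j)+\kappa_ju(b_j),\qquad\kappa_j=\frac{\eta_{x_j}t(-s_j)}{p_{-,0}(b_j)p^*_{+,0}(w_j)},\quad\kappa_j'=1-\kappa_jH_j(b_j,w_j).$$
By \eqref{eq:p} and the value of $\hat E$ on the face $x_j$, these coefficients are holomorphic and bounded on $\mc U$. They are chosen so that $d_j(s_j)=1$ and $d_j(s_j-1)=0$. Any $e\in\mc E$ other than $s$ has a coordinate equal to $s_j-1$. Hence $\mc C(\mc O^*)=1$.

\begin{Prop}\label{Prop:surgery}
For $R$ large and $s\in\mc U$, we have $\tau(\mc O^*)\neq0$. For all defects $\mc O$,
$$\frac{\tau(\mc O)}{\tau(\mc O^*)}=\mc C(\mc O)+O(R^{|\sigma|^2-\Delta-1/(2n)}).$$
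\end{Prop}
\begin{proof}
On $\mc V$ we have $\Delta(\sigma,0)=|\sigma|^2$. So for $\mc U$ small enough, $\det\mathbf M(\mc O^*)=1+O(R^{-1/(2n)})$.

Suppose that $\tau(\mc O^*)=0$. Then $K_{\mc O^*}K^{-1}$ has a finitely supported null vector $\varphi\neq0$. The section $u=K^{-1}\varphi$ is a non-zero element of $\mc H$ with $\ell u=0$. As $\mathbf M(\mc O^*)$ is invertible, $\xi=0$ and $X=0$. Lemma \ref{Lem:modes} then gives $Y=0$ and $u=0$, a contradiction.

If $\tau_0\neq0$, every $\xi$ supported on $V$ comes from $u=S\xi\in\mc H$, and $X$ is a linear function of $\xi$. Column operations give $\det\mathbf M(\mc O)=\det(\ell S)\det\mathbf M_{22}$, and likewise for $\mc O^*$. Therefore $\tau(\mc O)/\tau(\mc O^*)=\det\mathbf M(\mc O)/\det\mathbf M(\mc O^*)$, which yields the estimate. The zero set of $\tau_0$ is nowhere dense and the estimate is uniform, so it extends by continuity. (Terms that enter or leave $\mc E$ as $s$ varies are within the error.)
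\end{proof}

\section{Electric correlators}

It remains to evaluate $\tau(\mc O^*)$. We compare it with
$$\mathsf m(s)=\prod_j\g(s_j)\prod_{i<j}|x_{ij}|^{2s_is_j}.$$

\subsection{Small exponents}

\begin{Lem}\label{Lem:small}
There is $\rho>0$ such that, for complex $s$ with $\sum s_j=0$ and all $|s_j|\leq\rho$, both $\tau_0$ and $\tau(\mc O^*)$ are $\mathsf m(s)(1+O(R^{-1/(2n)}))$.
\end{Lem}
\begin{proof}
Proposition \ref{Prop:surgery}, applied to empty defects, gives $\tau_0/\tau(\mc O^*)=1+O(R^{-1/(2n)})$. In particular $\tau_0\neq0$, and $S$ exists. Write $O^*(a)$ for $O(R^{C\rho}a)$, with $C$ an absolute constant.

{\bf Step 1.} We have $v_b(w)=O^*(|b-w|^{-1})$. Outside the range of \eqref{eq:near}, Lemma \ref{Lem:fd} gives
\begin{equation}\label{eq:far}
(v_bK)(b')=O^*(r(b')^{-2}|b-b'|^{-1}).
\end{equation}
If $u$ is $O(1/|b|)$ at infinity and $Ku$ is finitely supported, Green's formula gives
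\begin{equation}\label{eq:param}
u(b)=\sum_Wv_b\,Ku-\sum_B(v_bK-\delta_b)u.
\end{equation}
Fix $w$. If $|w-x_j|\leq R/8$ for some $j$, let $u=S(\cdot,w)-\ind_{D_j}H_j(\cdot,w)$. Otherwise let $u=S(\cdot,w)-\ind_{B(w,R/16)}K^{-1}(\cdot,w)$. In both cases $Ku=O^*(1/R)$, and $Ku$ is supported within $O(1)$ of a circle on which $r\geq R/16$.

Let $a=\sup|u|$, and let $a'$ be the supremum over $\{r\geq R/100\}$. From \eqref{eq:param}, $a'=O^*((1+a)/R)$. The Cauchy formula with kernel $H_i$ in $B(x_i,R/50)$ gives $a=O^*(a')$. For $\rho$ small we conclude that $a=O^*(1/R)$. Consequently
\begin{equation}\label{eq:apriori}
S(b,w)=O^*\big(1/\min(|b-w|,R)\big),\qquad S-H_j=O^*(1/R)\ \text{ on }B(x_j,R/8)^2.
\end{equation}

{\bf Step 2.} Let $(wb)$ be an edge with $R^{1/2}\leq r(b)\leq CR$. Apply \eqref{eq:param} to $S(\cdot,w)$, using \eqref{eq:near}, \eqref{eq:far} and \eqref{eq:apriori}. We find $S(b,w)=v_b(w)+O^*(r(b)^{-2})$. Expanding \eqref{eq:vb} near the diagonal,
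\begin{equation}\label{eq:diag}
2\pi(S-K^{-1})(b,w)=\sum_i\frac{s_i}{w-x_i}-\eta_b\bar\eta_w\sum_i\frac{s_i}{\overline{w-x_i}}+O^*(r(b)^{-2}).
\end{equation}

{\bf Step 3.} Differentiating $\det(K_sK^{-1})$ and the centring of $h$, we get
$$d\log\tau_0=\sum_j\Sigma(\gamma_j;S-K^{-1})\,ds_j.$$
On the initial piece of $\gamma_j$ of length $2R^{1/2}$, use \eqref{eq:apriori} and Lemma \ref{Lem:barnes}. On the rest, use \eqref{eq:diag} and the identity $(f'-f)\eta_b\bar\eta_w=-\overline{(f'-f)}$ from \eqref{eq:forms}. This gives a Riemann sum for $-2\sum_is_i\int d\log|z-x_i|$. The logarithms at the junction cancel, and
$$\Sigma(\gamma_j;S-K^{-1})=\frac{\g'(s_j)}{\g(s_j)}+2\sum_{i\neq j}s_i\log|x_{ij}|-2\sum_is_i\log|o-x_i|+O^*(R^{-1/2}).$$
The third term does not depend on $j$, and drops out because $\sum ds_j=0$. Integrating from $s=0$ gives $\log(\tau_0/\mathsf m)=O(R^{-1/4})$ for $\rho$ small.
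\end{proof}

\subsection{General exponents}

\begin{Lem}\label{Lem:cont}
There is $\eps=\eps(n)>0$ such that $\tau(\mc O^*)=\mathsf m(s)(1+O(R^{-\eps}))$, uniformly in $s\in\mc V$.
\end{Lem}
\begin{proof}
Let $\Omega$ be a thin convex neighbourhood of $[0,1]$ in $\C$, such that $\zeta s\in\mc U$ and $|\Im(\zeta s_j)|\leq\rho$ for $\zeta\in\Omega$ and $s\in\mc V$. By Proposition \ref{Prop:surgery},
$$\varphi(\zeta)=\log\frac{\tau(\mc O^*)}{\mathsf m}(\zeta s)$$
is holomorphic on $\Omega$. By Lemma \ref{Lem:small}, a suitable branch is $O(R^{-1/(2n)})$ in a fixed neighbourhood of $0$.

The defect $\mc O_j^*$ multiplies the weights of the edges at $w_j$ by bounded complex numbers. So $\tau(\mc O^*)$ is the expectation of a bounded variable times $e^{2i\pi\sum\zeta s_jh(x_j)}$. Using Lemma \ref{Lem:small} again, $|\tau(\mc O^*)(\zeta s)|\leq C\tau_0(i\Im(\zeta s))\leq R^C$. Since $|\mathsf m|\geq R^{-C}$, we have $\Re\varphi\leq C\log R$.

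Map $\Omega$ conformally onto the unit disc, fixing $0$. The Borel--Carath\'eodory inequality gives $\varphi=O(\log R)$ on compact sets. By the three circles theorem, $|\varphi(1)|\leq CR^{-\vartheta/(2n)}\log R$, with $\vartheta>0$ depending only on $\Omega$ and $\rho$.
\end{proof}

Combining this with Proposition \ref{Prop:surgery}, we have proved the following.

\begin{Thm}\label{Thm:general}
Let $s\in\mc V$, and let $\mc O_1,\dots,\mc O_n$ be defects with $\sum q_j=0$. Under \eqref{eq:sep},
$$\tau(\mc O)=\sum_{e\in\mc E}\pm\prod_j\g(s_j)d_j(e_j)\prod_{i<j}|x_{ij}|^{2e_ie_j+q_iq_j/2}\Big(\frac{x_{ij}}{|x_{ij}|}\Big)^{m_i^+m_j^+-m_i^-m_j^-}+O(R^{-\Delta-\eps}),$$
with the coefficients \eqref{eq:d} and the signs of \eqref{eq:C}.
\end{Thm}

\begin{Thm}\label{Thm:electric}
The estimate \eqref{eq:mainel} holds uniformly in $s\in\R^n$ with $\sum s_j\in\Z$.
\end{Thm}
\begin{proof}
Adding $1$ to $s_j$ multiplies the expectation and the sum by $\eta_{x_j}$, so we may assume $s\in\mc V$. Take empty defects, and consider the term of \eqref{eq:minors} corresponding to $e=s+m$. Then $m^\pm=\pm m$.

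Let $a=\sum_j\max(m_j,0)$, so that $|\mc I|=2a$. For real $s$ we have $\Psi^\dagger(z,w)=-\overline{\Psi(w,z)}$. Hence $\det A_{\mc I\mc J}$ is $(-1)^a$ times the squared modulus of \eqref{eq:cauchy}. The matrix $T_{\mc J\mc I}$ consists of two diagonal blocks of size $a$ in antidiagonal position. By the functional equation of $G$, its determinant is
$$(-1)^a\prod_j\eta_{x_j}^{-m_j}\frac{\g(s_j+m_j)}{\g(s_j)}.$$
The signs cancel, and Theorem \ref{Thm:general} gives \eqref{eq:mainel}.
\end{proof}

If $\sum s_j=0$ and $\max s_j-\min s_j<1$, the term $e=s$ dominates. In particular the constants of Section 7 of \cite{Dub} do not depend on the graph, once its scale is fixed. At the endpoint $s=\frac12$, two terms have the same order:
$$\E\,e^{i\pi(h(x)-h(y))}=\g(\tfrac12)^2(1+\eta_x\bar\eta_y)|x-y|^{-1/2}+O(R^{-1/2-\eps}).$$
For the three-point function raised in Section 7.3.1 of \cite{Dub}, there are three:
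$$\E\,e^{\frac{2i\pi}3(h(x)+h(y)+h(z))}=\g(\tfrac13)^2\g(\tfrac23)\sum_{\rm cyclic}\eta_z\frac{|x-y|^{2/9}}{|x-z|^{4/9}|y-z|^{4/9}}+O(R^{-2/3-\eps}).$$

\section{Monomers and islets}

\subsection{Islets as defects}

An {\em islet} is any finite set $I$ of vertices. Its charge is $q=|I\cap B|-|I\cap W|$. Given islets $I_j\subset B(x_j,L)$ with $\sum q_j=0$, set
$$\Mon(I_1,\dots,I_n)=\lim\frac{\mc Z(\Xi\setminus\bigcup_jI_j)}{\mc Z(\Xi)},$$
where the limit is along an exhaustion.

The number of odd charges is even. So we can choose $s_j\in\{0,\pm\frac12\}$ with $s_j\equiv q_j/2$ modulo $1$ and $\sum s_j=0$; then $s\in\mc V$. For each $v\in I_j$, join a face at $v$ to $x_j$ by a dual path of bounded length. Let $K'$ be $K_s$ with signs reversed across these paths. A cycle avoiding the islets then has a number of sign changes with the same parity as the number of removed vertices it encloses. So $K'$ is a Kasteleyn matrix for $\Xi\setminus\bigcup I_j$, as in \cite{FS}.

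Let $V_j$ consist of the white vertices in a ball containing $I_j$ and these local modifications. Let $\ell_j$ consist of the rows of $K'$ indexed by $V_j\setminus I_j$, together with the evaluations at $I_j\cap B$. After increasing $L$, this is a defect of charge $q_j$. By \eqref{eq:limit}, the limit defining $\Mon$ exists and equals $|\tau(\mc O)|$. Here $\mc E=\{0\}$ and $\Delta=\sum q_j^2/4$. Thus Theorem \ref{Thm:general} gives \eqref{eq:mainmon}, with
\begin{equation}\label{eq:c}
c(I)=(2\pi)^{-q/2}\,\g(s)\,|d(0)|.
\end{equation}
The factors $(2\pi)^{-q_j/2}$ have product $1$, and are included to make the two colours symmetric.

For a black vertex $b$ on the face $x$, we can take $V=\emptyset$ and let $\ell$ be evaluation at $b$. For a white vertex $w$ on $x$, we can take $V=\{w\}$ and no form. With $s=\pm\frac12$, $d(0)$ is $p_{\mp,0}(b)$ or $p^*_{\pm,0}(w)$. By \eqref{eq:p}, these have moduli $\Gamma(\frac12)$ and $\Gamma(\frac12)/2\pi$. In all four cases
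\begin{equation}\label{eq:cmono}
c(\{v\})=G(\tfrac32)^2/\sqrt{2\pi}.
\end{equation}
Any islet $I$ can be completed to a neutral system by $|q|+2$ distant monomers. Then \eqref{eq:mainmon} and \eqref{eq:cmono} express $c(I)$ as a limit of rescaled correlations. So $c(I)$ does not depend on the choice of $x$, $s$, $V$ or the paths, and is unchanged if the two colours of $M$ are exchanged.

\subsection{Positivity}

Some condition is needed for $c(I)>0$, since an islet may isolate a vertex. The obvious necessary condition is sufficient.

\begin{Lem}\label{Lem:pos}
We have $c(I)>0$ if and only if $M\setminus I$ has a perfect matching.
\end{Lem}
\begin{proof}
If $c(I)>0$, the correlation of $I$ with distant monomers is positive. So $M\setminus I$ has matchings covering arbitrarily large balls, and a perfect matching by compactness.

Conversely, let $\mathfrak m_0$ be a perfect matching of $M\setminus I$, and suppose that $c(I)=0$. We may assume $q\geq0$ and $s\in\{0,\frac12\}$, so that $\mc J=\emptyset$ in \eqref{eq:ground}. We work with the single puncture $x$.

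{\bf Step 1.} Multiply finitely many edge weights by positive numbers, and modify $K'$ and $V$ accordingly. This changes the correlations of $I$ with distant monomers by a bounded factor. By Theorem \ref{Thm:general}, $d(0)$ still vanishes.

Let $\mc F$ be the space of pairs $(\xi,X)$, with $\xi$ finitely supported and $X\in\C^{\mc I}$. To such a pair we associate $u=H\xi+p_{\mc I}X$. Every finitely supported $u$ arises in this way, because $HK=\Id$. Consider the map
$$\mc K:(\xi,X)\longmapsto\big((K'u)_{|W\setminus I},\ u_{|I\cap B}\big),$$
with values in finitely supported functions. It is block triangular, with an identity block and a square block of determinant $d(0)$. So its kernel and cokernel have the same finite, positive dimension. Choose the weights so that this dimension is minimal.

Take a non-zero element of the kernel, with associated function $u$. Take a non-zero linear form $(v,v')$ vanishing on the range, and extend $v$ by $0$ to $I\cap W$. Then $v=-\ell H$, where $\ell=v(K'-K)+v'$ is finitely supported. Testing against finitely supported functions gives $vK'=-v'$. In particular $v\neq0$, and $vK'=0$ outside $I$.

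We claim that
\begin{equation}\label{eq:uv}
u(b)v(w)=0\quad\text{for every edge }(wb).
\end{equation}
Otherwise, change the weight of an edge where this fails. Pairing with $(v,v')$ shows that every element of the new kernel vanishes at $b$, and so belongs to the old kernel. As $u(b)\neq0$, the dimension has decreased, contrary to minimality.

{\bf Step 2.} Neither $u$ nor $v$ is a non-zero finitely supported function. To see this, let $\Xi$ be induced by the endpoints of finitely many dimers of $\mathfrak m_0$, chosen to cover the support in question. A cycle in $\Xi$ encloses an even number of vertices of $M\setminus(I\cup\Xi)$, since $\mathfrak m_0$ matches these among themselves. So $K'$, written with a cut from $x$ to infinity, is a Kasteleyn matrix for $\Xi$. It is invertible because $\Xi$ has a perfect matching. Hence it has no null vector on either side.

{\bf Step 3.} By \eqref{eq:split} and Lemma \ref{Lem:H}, $u$ and $v$ have asymptotic expansions in the functions $f^\pm_\lambda$, $\lambda\in s+\Z$. Neither expansion is trivial. For $v$, this follows from Step 2 and 3. of Lemma \ref{Lem:H}. For $u$, triviality would force $X=0$ and finite support, hence $u=0$ and $\xi=Ku=0$.

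Keep the leading terms and use \eqref{eq:powers}. For vertices $b,w$ on a face $f$ tending to infinity,
$$|u(b)|=|f-x|^\lambda\big(|a_1+a_2\eta_b|+o(1)\big),\qquad|v(w)|=|f-x|^{\lambda'}\big(|a_3+a_4\bar\eta_w|+o(1)\big).$$
The moduli of the $a_i$ do not depend on $f$, and neither $(a_1,a_2)$ nor $(a_3,a_4)$ is zero. For distinct vertices $y,y'$ of $f$ with the same colour, $|\eta_y-\eta_{y'}|=|y-y'|$ is bounded below. So $v(w)\neq0$ at some white vertex $w$ of $f$, and $u(b)\neq0$ at one of its two neighbours on $f$. This contradicts \eqref{eq:uv}.
\end{proof}

We can now state the result on islets.

\begin{Thm}\label{Thm:islets}
Let $M$ be a bipartite isoradial graph satisfying \eqref{eq:angles}. Let $I_j\subset B(x_j,L)$ be islets with charges $q_j$, $\sum q_j=0$. Under \eqref{eq:sep},
$$\Mon(I_1,\dots,I_n)=\Big(\prod_jc(I_j)+O(R^{-\eps})\Big)\prod_{i<j}|x_i-x_j|^{q_iq_j/2}.$$
The constant $c(I)$ is given by \eqref{eq:c}. It is positive if and only if $M\setminus I$ has a perfect matching.
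\end{Thm}

\subsection{Explicit constants}

From \eqref{eq:cmono} we obtain the universal form of the Fisher--Stephenson asymptotics.

\begin{Cor}\label{Cor:mono}
For black vertices $b_1,\dots,b_p$ and white vertices $w_1,\dots,w_p$ at mutual distances of order $R$,
$$\Mon(b_1,\dots,w_p)=\Big(\frac{G(\frac32)^4}{2\pi}\Big)^p\left|\frac{\prod_{i<j}(b_i-b_j)(w_i-w_j)}{\prod_{i,j}(b_i-w_j)}\right|^{1/2}(1+O(R^{-\eps})).$$
\end{Cor}

In particular the constant for $p$ pairs is the $p$-th power of the constant for one pair, as expected in Section 8.3 of \cite{Dub}. In our normalisation, the square lattice has edge length and weights $\sqrt2$. For $\Z^2$ with unit weights, the pair constant is therefore $2^{1/4}G(\frac32)^4/2\pi=0.24737\ldots$, which is Hartwig's value on the diagonal \cite{Har}.

\begin{Cor}\label{Cor:hex}
Consider uniform lozenge tilings of the triangular lattice with unit side. Remove lattice triangles of fixed sides $k_j$ and charges $q_j=\pm k_j$, with $\sum q_j=0$, at mutual distances $d_{ij}$ of order $R$. Their correlation is
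$$\prod_j\frac{3^{k_j^2/8}}{(2\pi)^{k_j/2}}G\Big(1+\frac{k_j}2\Big)^2\ \prod_{i<j}d_{ij}^{\,q_iq_j/2}\ (1+O(R^{-\eps})).$$
\end{Cor}
\begin{proof}
By symmetry, it is enough to compute the constant of a triangle of charge $k>0$. Because of forced lozenges, removing it amounts to removing the row $I=\{b_1,\dots,b_k\}$ of black unit triangles along its base. Let $x$ be the end of the base next to $b_1$. No cycle avoiding $I$ separates $x,b_1,\dots,b_k$. So we can take $V=\emptyset$ and let $\ell$ consist of the evaluations at the $b_a$.

For two unit vectors $\alpha,\beta$ with $|\beta-\alpha|=\sqrt3$, we have $E_{b_a}(z)=(1+\alpha z)^{a-1}(1+\beta z)^{-a}$. Triangular row operations replace this with $(1-\alpha/\beta)^{a-1}(1+\beta z)^{-a}$. The transform of $(1+\beta z)^{-a}$ is $\binom{\lambda+a-1}{a-1}\beta^\lambda$.

By \eqref{eq:p}, the columns of $d(0)$ correspond to the $k$ consecutive values $\lambda=s-m^-,\dots,s+m^+-1$, where $m^\pm=\frac k2\mp s$. By Vandermonde's formula, the matrix of binomial coefficients has determinant $1$. The Gamma factors in \eqref{eq:p} turn $\g(s)$ into $G(1+s+m^+)G(1-s+m^-)$. Hence
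$$c(I)=3^{k(k-1)/4}(2\pi)^{-k/2}G(1+\tfrac k2)^2.$$
Passing from weights $\sqrt3$ to weights $1$ contributes $3^{k/4}$ for each hole. The change of units $|x_{ij}|=\sqrt3\,d_{ij}$ contributes $3^{-k^2/8}$. The total power of $3$ is $k^2/8$.
\end{proof}

These are the constants predicted in \cite{CF}. For $k=1$, the monomer pair correlation of the hexagonal lattice is asymptotic to $3^{1/4}G(\frac32)^4/(2\pi\sqrt d)$, uniformly in the direction.

\end{document}
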